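\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\subset}{\subseteq}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\freeglued}{\mathbin{\tilde *}}
\newcommand{\tensorglued}{\mathbin{\tilde\times}}
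\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}
\title[Quantum groups between $S_n^+$ and $U_n^+$]{Quantum groups between $S_n^+$ and $U_n^+$:\\ the free case without easiness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tarrago and Weber described all easy quantum groups $S_n^+\subset G\subset U_n^+$. We remove the easiness assumption and classify all compact matrix quantum groups in this range, for every $n\geq 5$.

If the fundamental representation is irreducible, then $G$ is conjugate to a free easy quantum group or to a complexification of $S_{n+1}^+$. Otherwise, $G$ belongs to one of two families, each indexed by a two-generated group together with a subgroup. As a consequence, the inclusions $H_n^+\subset O_n^+$ and $S_n^+\subset S_{n+1}^+$ are maximal for $n\geq5$. The classification fails for $n=4$.
\end{abstract}

\maketitle

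\section*{Introduction}

A compact matrix quantum group in the sense of Woronowicz \cite{Wo87} is determined by its intertwiner spaces \cite{Wo88}. For Wang's quantum permutation group $S_n^+$ \cite{Wa98}, these spaces are spanned by linear maps $T_p$ attached to noncrossing partitions $p$. A quantum group between $S_n^+$ and the free unitary quantum group $U_n^+$ \cite{Wa95} is therefore the same thing as a tensor category of \emph{linear combinations} of two-colored noncrossing partitions. It is called easy if this category is spanned by partitions. The easy quantum groups between $S_n^+$ and $O_n^+$ were listed by Banica and Speicher \cite{BS} and by Weber \cite{We}. In the unitary case, Tarrago and Weber found all categories of noncrossing partitions \cite{TW2}, and the main theorem of \cite{TW1} constructs the corresponding quantum groups from a few basic ones by free and tensor complexifications.

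It has since turned out that these lists do not contain all intermediate quantum groups. Gromada and Weber \cite{GW1} observed that $S_{n+1}^+$, in its $n$-dimensional irreducible representation, lies between $S_n^+$ and $O_n^+$, that so does a non-easy conjugate of $H_n^+$, and that further examples arise from products with $\Z_2$. They also carried out a computer search among generators on at most four points \cite{GW2}. More general products and complexifications are studied in \cite{GW3,Gr}, and noncrossing categories of partitions with other sets of colors in \cite{Fr}. Excluding non-easy quantum groups is harder than constructing them, since a relation may involve arbitrarily many points and arbitrarily many partitions; see \cite{Ba18} for results on combinations of two partitions. As far as we know, no classification beyond the easy case was available, not even between $H_n^+$ and $O_n^+$.

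Our main result is the classification of \emph{all} quantum groups $S_n^+\subset G\subset U_n^+$ for $n\geq5$, see Theorems \ref{ThmIrr} and \ref{ThmRed}. If the fundamental representation is irreducible, then up to conjugation only one series has to be added to the list of Tarrago and Weber. It consists of the complexifications of $S_{n+1}^+$. If the fundamental representation is reducible, there are uncountably many quantum groups. One family is indexed by all subgroups of all two-generated groups, and the other one by certain actions of two-generated groups on trees. The bound $n\geq5$ cannot be lowered to $4$.

Let us describe the method. Restricting a representation of $G$ to $S_n^+$ decomposes it according to spin. A shortest unexpected relation of $G$ is a fixed vector on whose short intervals the distribution of the spin is known exactly, by Schur's lemma. We show that no fixed vector of $S_n^+$ has these distributions. One may think of the spin of an interval as the distance between two vertices of a closed polygon in a negatively curved space: the known distributions make the polygon too straight to close up. The actual proofs are estimates for quantum $6j$-symbols.

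Section \ref{SectSpin} contains the tools, and the classification is stated in Section \ref{SectMain}. We treat alternating tensor powers of one representation in Section \ref{SectOne} and general tensor products in Section \ref{SectWords}. The theorems are proven in Section \ref{SectProofs}, and we close with remarks on $n=4$ and on open problems in Section \ref{SectConcluding}.

\section{Representations and spins}\label{SectSpin}

\subsection{Conventions}

Throughout, $n\geq5$, $N:=n-1$, and $G$ is a compact matrix quantum group with $S_n^+\subset G\subset U_n^+$ and fundamental representation $u$. We identify quantum groups having the same Hopf $*$-algebra $\Pol(G)$ and the same $u$. Representations are unitary and finite-dimensional. Unless stated otherwise, irreducibility and intertwiners refer to $G$. Since $G$ is of Kac type, a cyclic shift of the tensor factors maps fixed vectors to fixed vectors.

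Write $\delta:=\sqrt n=q+q^{-1}$ with $0<q<1$. Put $[k]:=(q^{-k}-q^k)/(q^{-1}-q)$, and let $\qbin{m}{k}$ be the corresponding binomial coefficients. The Chebyshev polynomials $U_k$ are normalized by $U_k(\delta)=[k+1]$. We put $D_j:=[2j+1]$, so that $D_1=N$ and $D_2=N^2-N-1$.

Let $e:=n^{-1/2}(1,\ldots,1)\in\C^n$ and let $E$ be the projection onto $\C e$. The restriction of $u$ to $S_n^+$ is $1\oplus v$, where $v$ is an irreducible representation on $e^\perp$; we always use a real orthonormal basis of $e^\perp$. The irreducible representations of $S_n^+$ are $V_0=1,V_1=v,V_2,\ldots$. They have dimensions $D_j$ and the fusion rules of $SO(3)$. The vectors $T_p$, for noncrossing partitions $p$, form a basis of the fixed vectors in each tensor power of $1\oplus v$. See \cite{Ba99,BS}.

\subsection{Bimodules and spins}

We will have to cut some representations into two halves. Suppose that a representation of $G$ on $Q=\C^M$ is a magic unitary, and that it is \emph{transitive}, i.e.\ its fixed vectors are constant. Then $Q$ is a connected $Q$-system in the representation category of $G$. The bimodules over the algebras $\C$ and $Q$ in this category form a rigid $C^*$-2-category with simple units, see for instance \cite{NY}. We write $\otimes$ for the relative tensor product. The $\C$-$\C$-bimodules are just the representations of $G$.

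A $Q'$-$Q''$-bimodule $Y$ has an underlying Hilbert space, whose trace and normalized trace we denote by $\Tr_Y$ and $\tau_Y$. Its categorical dimension is $d(Y)=\dim Y/\sqrt{\dim Q'\dim Q''}$. By transitivity, the $M$ subspaces into which a left or right action of $Q$ decomposes $Y$ have equal dimensions. Hence normalized categorical partial traces are trace preserving conditional expectations.

For $G=S_n^+$ and $Q=\C^n$, this 2-category is the shaded Temperley-Lieb category with loop parameter $\delta$. Its irreducible bimodules $V_j$ have dimensions $D_j$ and the fusion rules of $SU(2)$. The \emph{spin} $j\in\frac12\N_0$ is an integer if the two algebras agree, and a half-integer otherwise. The generator $V_{1/2}$ is $\C^n$, viewed as a left or right $\C^n$-module. Under $1\oplus v=V_{1/2}\otimes V_{1/2}$, the Temperley-Lieb diagrams on $2k$ points are nonzero multiples of the vectors $T_p$, for noncrossing partitions $p$ of $k$ points.

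For general $G$, we only meet $Q=\C^n$ and $Q=\C^{n+1}=\C^n\oplus\C$, with $S_n^+$ acting in the usual way on $\C^n$. Every bimodule then restricts to a direct sum of bimodules $V_j$ over the summands of $Q$. In this way, every tensor factor or interval of tensor factors has a spin, which we regard as a selfadjoint operator. We write $\mathbf 1_{j=1}$ and so on for spectral projections of spins.

\begin{lem}\label{LemSchur}
Let $Y$ be irreducible, let $x$ be an endomorphism of $Z\otimes Y\otimes Z'$ over $G$, and let $T$ be an endomorphism of $Y$ over $S_n^+$. Then $\tau(x(1\otimes T\otimes 1))=\tau(x)\tau_Y(T)$.
\end{lem}
\begin{proof}
The partial trace of $x$ over $Z$ and $Z'$ lies in $\End(Y)=\C$.
\end{proof}

\subsection{Temperley-Lieb bimodules}\label{SectTL}

Let $\beta$ be an irreducible bimodule of dimension $d>2$. We denote by $W_j(\beta)$ the range of the Jones-Wenzl projection in the alternating product $\beta\otimes\bar\beta\otimes\beta\otimes\cdots$ with $j$ factors. We write $W_j$ for either $W_j(\beta)$ or $W_j(\bar\beta)$, as the context requires. Its dimension is $d_j:=U_j(d)$, and tensoring $W_j$ with the next factor gives $W_{j-1}\oplus W_{j+1}$.

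\begin{defn}
We say that $\beta$ is \emph{Temperley-Lieb} if all $W_j(\beta)$ and $W_j(\bar\beta)$ are irreducible.
\end{defn}

Suppose that all $W_j$ with $j<m$ are irreducible. Then $W_m$ is irreducible if and only if the endomorphism algebra of the alternating product of length $m$ has Catalan dimension. By rotation, this condition is the same for $W_m(\beta)$ and for $W_m(\bar\beta)$.

The next lemma expresses the torsion-freeness of the $SU(2)$ fusion rules, which is due to Arano and De Commer \cite{AD}, following Voigt \cite{Vo}. We include the short argument.

\begin{lem}\label{LemTorsion}
Let $\beta$ be Temperley-Lieb and let $Y$ be an irreducible bimodule such that $Y\otimes\beta$ is defined.
\begin{itemize}
\item[(a)] If $Y\otimes\beta$ is irreducible, then so is $Y\otimes W_j(\beta)$ for all $j$.
\item[(b)] Otherwise $Y\cong Y_0\otimes W_j$, where $j\geq1$, the product defining $W_j$ ends with $\bar\beta$, and $Y_0\otimes W_{j-1}$ is an irreducible summand of $Y\otimes\beta$.
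\end{itemize}
\end{lem}
\begin{proof}
Consider the connected bipartite fusion graph obtained from $Y$ by tensoring on the right alternately with $\beta$ and $\bar\beta$. It has $\dim\Mor(\bar Y\otimes Y,(\beta\otimes\bar\beta)^{\otimes k})$ closed walks of length $2k$ at $Y$. This number is $O(4^kk^{-3/2})$, because $\bar Y\otimes Y$ contains only finitely many $W_{2j}$. So the graph has norm at most $2$. It is infinite, as the dimension is a positive eigenfunction with eigenvalue $d>2$. The infinite connected graphs of norm at most $2$ are $A_\infty$, $A_{\infty,\infty}$ and $D_\infty$ \cite[Sect.~1.4]{GHJ}. In the last two, the number of closed walks is of order $4^kk^{-1/2}$. Thus the graph is $A_\infty$. If $Y_0$ is its end vertex, the $j$-th vertex is $Y_0\otimes W_j$, by the recursion for the $W_j$. Case (a) occurs if $Y$ is the end vertex, and case (b) otherwise.
\end{proof}

\subsection{Two inequalities for spins}

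\begin{lem}\label{LemRacah}
On $V_i\otimes V_a\otimes V_j$, let $P$ be the projection onto $V_i\otimes V_{a+j}$ and let $P'$ be the projection onto $V_{i+a}\otimes V_j$. On the part of total spin $J=i+a+j-k$, we have $P+P'\leq 1+c$, where $c=c(i,a,j;J)\geq0$ is given by
\[
c^2=\qbin{2i}{k}\qbin{2j}{k}\Big/\left(\qbin{2i+2a}{k}\qbin{2j+2a}{k}\right)\qquad\text{if }k\leq\min(2i,2j),
\]
and $c=0$ otherwise. Moreover, $PP'P=c^2P$ and $P'PP'=c^2P'$ on this part.
\end{lem}
\begin{proof}
On the multiplicity space of $V_J$, both projections have rank at most one, and both are nonzero exactly if $k\leq\min(2i,2j)$. The cosine of the angle between them is then the modulus of a unitary $6j$-symbol. In the $q$-Racah formula for this symbol \cite{KR,KL}, the sum consists of a single term, and we obtain the stated value.
\end{proof}

For the second inequality, put $\psi(j):=U_{2j}'(\delta)/U_{2j}(\delta)$. This is the derivative of the central states used by Brannan \cite{Br}, and it appears as a generating functional in \cite{CFK}. For $h>0$ we have
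\begin{equation}\label{EqConvex}
\frac{U_k'(2\cosh h)}{U_k(2\cosh h)}=\frac{(k+1)\coth((k+1)h)-\coth h}{2\sinh h},
\end{equation}
which vanishes at $k=0$ and is strictly increasing and convex in $k$. For a bimodule $Y$, let $\Psi(Y):=\tau_Y(\psi(\textnormal{spin}))$. Then $\Psi(\bar Y)=\Psi(Y)$ and
\begin{equation}\label{EqAdd}
\Psi(Y\otimes Z)=\Psi(Y)+\Psi(Z).
\end{equation}
Indeed, for $V_a\otimes V_b$ this follows by differentiating the identity $U_{2a}U_{2b}=\sum_JU_{2J}$. The general case follows by averaging, since each summand of the middle algebra has the same weight in $Y$, in $Z$ and in $Y\otimes Z$.

The following is a strict form of the quadrilateral inequality for functions of negative type.

\begin{lem}\label{LemSquare}
Suppose that $abc=0$, or that $a=c=\frac12$, or that $a=c=1$ and $b\in\N_0$. On $V_a\otimes V_b\otimes V_c$, let $j_{12}$, $j_{23}$ and $J$ be the spins of the first two, the last two and all three factors. Then
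\[
\Delta:=\psi(a)+\psi(b)+\psi(c)+\psi(J)-\psi(j_{12})-\psi(j_{23})
\]
is positive, and it is positive definite if $b\neq0$ and $c\neq0$.
\end{lem}
\begin{proof}
If $a$, $b$ or $c$ vanishes, then $\Delta$ equals $\psi(c)$, $\psi(J)$ or $\psi(a)$ respectively. Otherwise, we fix $J$ and use the projections $P,P'$ of Lemma \ref{LemRacah}. If $J=b\pm2a$, then $j_{12}=j_{23}=b\pm a$, and $\Delta\geq2\psi(a)$ by convexity. We turn to the other values of $J$.

\emph{Case 1: $a=c=\frac12$.} Only $J=b$ remains. Put $\gamma:=\psi(b+\frac12)-\psi(b-\frac12)$ and $r:=[2b+2]/(\delta[2b+1])$. By \eqref{EqAdd}, $\psi(\frac12)+\psi(b)=\psi(b-\frac12)+r\gamma$. Hence $\Delta=\gamma(2r-P-P')$. This is positive definite, since
\[
P+P'\leq1+\frac1{[2b+1]}<1+\frac{q^{2b+1}+q^{-2b-1}}{\delta[2b+1]}=2r.
\]

\emph{Case 2: $a=c=1$.} Put $\gamma:=\psi(b+1)-\psi(b)$ and $\gamma':=\psi(b)-\psi(b-1)\leq\gamma$. By \eqref{EqAdd},
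\[
2\psi(1)=2\,\frac{D_{b+1}\gamma-D_{b-1}\gamma'}{ND_b}\geq2\gamma\,\frac{q^{-2}-q^2}{N}=2\gamma\,\frac{\sqrt{n(n-4)}}{n-1}\geq\frac{\sqrt5}2\gamma>\frac{13}{12}\gamma.
\]
If $J=b\pm1$, then $j_{12},j_{23}\leq\max(b,J)$, so $\Delta\geq2\psi(1)-\gamma$. If $J=b$, then $\Delta\geq2\psi(1)-\gamma(P+P')$ and $c(1,b,1;b)=\qbin{2b+2}{2}^{-1}\leq\frac1{N(N-1)}\leq\frac1{12}$.
\end{proof}

\section{The quantum groups between $S_n^+$ and $U_n^+$}\label{SectMain}

We need three constructions. The main results are in Section \ref{SectThms}.

\subsection{Conjugation}

For $\lambda\in\T$, the unitary $F_\lambda:=\lambda E+(1-E)$ commutes with $1\oplus v$. Hence $F_\lambda uF_\lambda^*$ is the fundamental representation of a quantum group $G^\lambda$, which again lies between $S_n^+$ and $U_n^+$. We call it a \emph{conjugate} of $G$. The case $\lambda=-1$ is due to \cite{GW1}.

\subsection{Products of quantum permutation groups with discrete groups}\label{SectProd}

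Let $\Lambda\subset\Gamma$ be discrete groups. We denote by $\mathcal A_M(\Gamma,\Lambda)$ the quotient of $\Pol(S_M^+)*\C[\Gamma]$ by the relations making $\Lambda$ commute with $\Pol(S_M^+)$. It is the Hopf $*$-algebra of a quantum subgroup of Wang's free product \cite{Wa95}. For $\Lambda=\Gamma$ we obtain the tensor product.

By a \emph{marked pair} $(\Gamma,\Lambda)$ we mean a group $\Gamma$ with two distinguished generators $s,t$, together with an arbitrary subgroup $\Lambda$. The generators may be equal or trivial.

Let $v'$ be the $n$-dimensional irreducible representation of $S_{n+1}^+$. We realize it on $\C^n$ by means of the isometry $\C^n\to\C^{n+1}$ which sends $f\in e^\perp$ to $(f,0)$, and $e$ to a positive multiple of $(1,\ldots,1,-n)$. Then $v'$ restricts to $1\oplus v$ on $S_n^+$.

\begin{defn}
\begin{itemize}
\item[(a)] For a marked pair $(\Gamma,\Lambda)$, the quantum group $S_n^+(\Gamma,\Lambda)$ is given by $\mathcal A_n(\Gamma,\Lambda)$ and the matrix $s\oplus tv$ on $\C e\oplus e^\perp$.
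\item[(b)] Let $k,d\in\N_0$ with $d\vert k$, and let $t$ be the generator of $\Z_k$, where $\Z_0=\Z$. The quantum group $S_{n+1}^+(k,d)$ is given by $\mathcal A_{n+1}(\Z_k,\langle t^d\rangle)$ and the matrix $tv'$.
\end{itemize}
\end{defn}

The entries of these matrices generate the algebras: $\overline{tv}\otimes tv=v\otimes v$ contains $v$, and $t$ is the only one-dimensional subrepresentation of $tv\otimes\overline{tv}\otimes tv$. Sending $\Gamma$ to $1$, we see that both quantum groups lie between $S_n^+$ and $U_n^+$.

The parameters can be recovered from the quantum group. We have just recovered $t$, and the counit of $S_M^+$ shows that $\Gamma$ embeds into $\mathcal A_M(\Gamma,\Lambda)$. Moreover, no element outside $\Lambda$ commutes with $\Pol(S_M^+)$. To see this, let $\Gamma$ act on $\ell^2(\Gamma)$ by left translation, and let $\Pol(S_M^+)$ act by the counit on $\ell^2(\Lambda)$ and by evaluation at a transposition on its complement.

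\subsection{Quantum groups associated to trees}\label{SectTrees}

\begin{defn}
A marked pair $(\Gamma,\Lambda)$ is \emph{arboreal} if $s\in\Lambda$, $t\notin\Lambda$, and the simple graph with vertex set $\Gamma/\Lambda$ and edges $\{g\Lambda,gt\Lambda\}$, $g\in\Gamma$, is a tree.
\end{defn}

Let $(\Gamma,\Lambda)$ be arboreal. A word $w=w_1\cdots w_k$ in $s^{\pm1},t^{\pm1}$ defines the walk $i\mapsto w_1\cdots w_i\Lambda$ in the tree, which crosses one edge for each letter $t^{\pm1}$. We call a noncrossing pairing of the letters $t^{\pm1}$ of $w$ \emph{admissible} if paired letters cross the same edge. By induction from the inner pairs outwards, it is equivalent to require that every subword beginning and ending with two paired letters lies in $\Lambda$. An admissible pairing exists if and only if the walk is closed, i.e.\ if $w\in\Lambda$.

We attach the space $\C$ to $s^{\pm1}$ and the space $e^\perp$ to $t^{\pm1}$. A pairing $p$ then gives a vector $T_p$ in the tensor product attached to $w$. Consider the span of the admissible $T_p$ if $w=1$ in $\Gamma$, and the zero space otherwise. These spaces contain the duality vectors. They are closed under tensor products, rotations and reflections, which concatenate, translate and reverse the walks. They are also closed under the contraction of two adjacent inverse letters, because the two letters of $tt^{-1}$ or $t^{-1}t$ cross the same edge. So Tannaka-Krein duality \cite{Wo88} applies.

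\begin{defn}
For an arboreal pair $(\Gamma,\Lambda)$, let $B_n^+(\Gamma,\Lambda)$ be the quantum group with fundamental representation $s\oplus y$ on $\C e\oplus e^\perp$ whose fixed vectors are the above spaces. Here, the letters $t$ and $t^{-1}$ stand for $y$ and $\bar y$.
\end{defn}

Clearly $S_n^+\subset B_n^+(\Gamma,\Lambda)\subset U_n^+$. Writing $u^w$ for the representation attached to $w$, we have $w=1$ if and only if $u^w$ has a nonzero fixed vector. Since noncrossing pairings are linearly independent, we have $w\in\Lambda$ if and only if $T_pT_p^*\in\End(u^w)$ for some noncrossing pairing $p$. So the quantum group determines the marked pair.

\subsection{The classification}\label{SectThms}

We use the complexifications $\freeglued$ and $\tensorglued$ of \cite{TW1}.

\begin{thm}[irreducible case]\label{ThmIrr}
Let $n\geq5$. The quantum groups $S_n^+\subset G\subset U_n^+$ with irreducible fundamental representation are exactly the conjugates of the following ones.

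\medskip
\begin{tabular}{lll}
easy: & $U_n^+$ and $H_n^+\freeglued\widehat\Z$\\
& $O_n^+\tensorglued\widehat{\Z_k}$ and $H_n^+\tensorglued\widehat{\Z_k}$, & $k\in2\N_0$\\
& $(\widehat{\Z_d}\wr_*S_n^+)\tensorglued\widehat{\Z_k}$, & $d\geq3$, $k\in\N_0$, $d\vert k$\\
& $\widehat\Z\wr_*S_n^+$\\
non-easy: & $S_{n+1}^+(k,d)$, & $k,d\in\N_0$, $d\vert k$
\end{tabular}
\end{thm}

\begin{thm}[reducible case]\label{ThmRed}
Let $n\geq5$. The quantum groups $S_n^+\subset G\subset U_n^+$ with reducible fundamental representation are exactly the following ones.

\medskip
\begin{tabular}{ll}
$S_n^+(\Gamma,\Lambda)$, & $(\Gamma,\Lambda)$ a marked pair\\
$B_n^+(\Gamma,\Lambda)$, & $(\Gamma,\Lambda)$ an arboreal marked pair
\end{tabular}
\medskip

\noindent The two families are disjoint, and $G$ determines the marked pair up to isomorphism.
\end{thm}

\begin{ex}
The easy quantum groups $(S_n^+\freeglued\widehat{\Z_d})\tensorglued\widehat{\Z_k}$ belong to the first family, with $\Gamma=\Z_k$, $s=t$ and $\Lambda=\langle t^d\rangle$. In the second family, $s=1$ and $\Lambda=\{1\}$ give $B_n^+$ for $\Gamma=\Z_2$, and $C_n^+$ for $\Gamma=\Z$. The pair $\Gamma=\Z_2*\Z_2$, $\Lambda=\langle s\rangle$ gives $B_n^{\#+}$. As there is a continuum of two-generated groups, there is a continuum of intermediate quantum groups, of which only countably many are easy.
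\end{ex}

In the orthogonal case, we infer that the irreducible examples found by Gromada and Weber \cite{GW1} are the only non-easy ones.

\begin{cor}\label{CorOrth}
Let $n\geq5$. There are exactly seven quantum groups $S_n^+\subset G\subset O_n^+$ with irreducible fundamental representation: $O_n^+$, and the conjugates with $\lambda=\pm1$ of $H_n^+$, $S_{n+1}^+(1,1)\cong S_{n+1}^+$ and $S_{n+1}^+(2,1)\cong S_{n+1}^+\times\widehat{\Z_2}$. The remaining ones are the $S_n^+(\Gamma,\Lambda)$ with $s^2=t^2=1$ and $t\in\Lambda$, and the $B_n^+(\Gamma,\Lambda)$ with $s^2=t^2=1$.
\end{cor}

\begin{cor}\label{CorMax}
For $n\geq5$, there is no quantum group strictly between $H_n^+$ and $O_n^+$, and none strictly between $S_n^+$ and $S_{n+1}^+$.
\end{cor}

The proofs of the two theorems follow the same scheme. Let $\beta$ be $u$ in the irreducible case, and its summand on $e^\perp$ in the reducible case.
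\begin{itemize}
\item We show that either $\beta$ is Temperley-Lieb, or it is a product of two Temperley-Lieb bimodules (Section \ref{SectOne}).
\item We show that all fixed vectors in products of these bimodules arise by cancelling neighbors (Section \ref{SectWords}).
\item We encode the possible cancellations in a pair of groups (Section \ref{SectProofs}).
\end{itemize}

\section{Alternating tensor powers}\label{SectOne}

In this section, $\beta$ is an irreducible representation of $G$ whose restriction to $S_n^+$ equals $v$ or $1\oplus v$. We call this restriction the \emph{type} of $\beta$. The dimension $d$ of $\beta$ is $N$ or $n$ accordingly.

\subsection{The second tensor power}\label{SectSecond}

For a noncrossing partition $\pi$ of $k$ points, let $[\pi]$ be the orthogonal projection of $T_\pi$ to $(e^\perp)^{\otimes k}$. It vanishes if $\pi$ has a singleton, and the other $[\pi]$ span the fixed vectors of $v^{\otimes k}$. For $k=4$ and $k=6$ there are $3$ and $15$ of them, so they form a basis by the fusion rules.

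\begin{lem}\label{LemMagic}
Let $M\geq5$ and let $\beta'$ be a representation of $G$ on $H:=(1,\ldots,1)^\perp\subset\C^M$. Suppose that $\End(\beta'\otimes\bar\beta')$ contains the projection $P$ onto the part of $H\otimes H$ which has spin one for $S_M^+$. Then $\beta'=tb$, where $t$ is a one-dimensional representation and $b$ is a representation such that $1\oplus b$ is a magic unitary on $\C^M$.
\end{lem}
\begin{proof}
The $S_M^+$-endomorphisms of $H\otimes H$ are spanned by $P$ and the two pairings, and this space is invariant under rotation. Hence $P\in\End(\bar\beta'\otimes\beta')$ as well. Write $P=SS^*$, where the real isometry $S:H\to H\otimes H$ is a multiple of the rotated vector $[123]$. Put $b:=S^*(\bar\beta'\otimes\beta')S$. Since the range of $S$ consists of symmetric tensors, the entries of $b$ are selfadjoint.

The ranges of $P\otimes1$ and $1\otimes P$ each contain the spins $0,1,2$ once. Their spin zero parts both equal $\C[123]$. Their spin one parts differ, because $[1234]-\frac1M[12|34]$ and $[1234]-\frac1M[14|23]$ are not proportional. Their spin two parts differ, because their complements in the spin two part of $H^{\otimes3}$ differ by Lemma \ref{LemRacah}. So the intersection of the ranges is $\C[123]$, and this is a subrepresentation $t$ of $\beta'\otimes\bar\beta'\otimes\beta'$. In other words, $\sum_k\beta'_{ik}b_{jk}=\delta_{ij}t$, i.e.\ $\beta'=tb$.

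It follows that $\bar\beta'\otimes\beta'=b\otimes b$ and $S\in\Mor(b,b\otimes b)$. The multiplication of $\C^M$ is a linear combination of maps built from $S^*$, the pairing on $H$ and the constant vector. So it is an intertwiner for the orthogonal representation $1\oplus b$, which is therefore a magic unitary.
\end{proof}

\begin{prop}\label{PropSecond}
Suppose that $W_2(\beta)$ is reducible.
\begin{itemize}
\item[(a)] If $\beta$ has type $v$, then $\beta=tb$ as in Lemma \ref{LemMagic}, with $M=n$.
\item[(b)] If $\beta$ has type $1\oplus v$, then after conjugation by some $F_\lambda$ one of the following holds: the diagonal matrices form a subrepresentation of $\beta\otimes\bar\beta$ on $M_n(\C)$, or $\beta=tb$ as in Lemma \ref{LemMagic}, with $M=n+1$.
\end{itemize}
\end{prop}
\begin{proof}
(a) As $W_2$ restricts to $V_1\oplus V_2$, Lemma \ref{LemMagic} applies.

(b) The restriction of $W_2$ is $V_0\oplus3V_1\oplus V_2$. Let $\mu\neq0$ be the complement in $W_2$ of the irreducible summand containing $V_2$. It restricts to $\epsilon V_0\oplus kV_1$ with $\epsilon\in\{0,1\}$. The multiplicity space of $V_1$ has an orthonormal basis given by positive multiples of the maps
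\[
f\mapsto ef^T,\qquad f\mapsto fe^T,\qquad f\mapsto(1-E)\diag(f)(1-E).
\]
Let $\Pi\in M_3(\C)$ be the projection of rank $k$ defined by $\mu$. The unit vector of $V_0\subset W_2$ has weight $N/n$ on $e\otimes e$. Lemma \ref{LemSchur}, applied to $E\otimes1$ and to $1\otimes E$, gives
\[
\epsilon\frac Nn+N\Pi_{11}=\frac{\epsilon+kN}n=\epsilon\frac Nn+N\Pi_{22},\qquad\text{so}\qquad \Pi_{11}=\Pi_{22}=\frac kn-\epsilon\frac{N-1}{nN}.
\]
This excludes $k=0$. Moreover $k-1\leq\Pi_{11}+\Pi_{22}\leq2k/n$, which forces $k=1$ because $n\geq5$.

So $\Pi$ projects onto a unit vector $(z_1,z_2,z_3)$. The moduli of its entries are nonzero and depend only on $\epsilon$, and we may take $z_3>0$. Taking adjoints in $M_n(\C)$ permutes the irreducible subrepresentations and preserves $V_2$. Thus it preserves $\mu$, and $z_2=\bar z_1$. Conjugation by $F_\lambda$ multiplies $z_1$ by $\lambda$. Consequently, for each $\epsilon$, the subspace $\mu$ is unique up to conjugation. For $H_n^+$ we have $\epsilon=0$, and $\mu$ consists of the traceless diagonal matrices. For the representation $v'$ of $S_{n+1}^+$ we have $\epsilon=1$, and $\mu$ is the range of the projection $P$ in Lemma \ref{LemMagic}. This gives the two alternatives.
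\end{proof}

\subsection{The higher tensor powers}

In subfactor language \cite{Jo}, the next proposition bounds the supertransitivity. It is the technical core of this article.

\begin{prop}\label{PropTL}
If $W_2(\beta)$ is irreducible, then $\beta$ is Temperley-Lieb.
\end{prop}
\begin{proof}
Otherwise, let $m\geq3$ be minimal such that $W_m$ is reducible. The spin $m$ occurs once in $W_m$. Let $p\neq0$ be the projection onto the complement of the irreducible summand containing it. The element $p-\tau(p)1$ of $\End(W_m)$ is nonzero. Its partial traces over the first and over the last factor vanish, as they are traceless elements of $\End(W_{m-1})=\C$. Rotating and normalizing, we obtain a fixed unit vector $x$ in an alternating product of length $2m$, which is annihilated by the contraction of any two cyclically adjacent factors.

We write $\langle T\rangle:=\langle Tx,x\rangle$. On an interval of $j<m$ factors, $x$ is supported in $W_j$. By Lemma \ref{LemSchur},
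\begin{equation}\label{EqMarg}
\langle T\rangle=\tau_{W_j}(T)
\end{equation}
for every $S_n^+$-intertwiner $T$ acting on such an interval. Here and below, an operator is compressed to a subspace before its trace on that subspace is taken.

\emph{Step 1: The case $m=3$, except for type $1\oplus v$ with $n=5$.}
Let $P_{12}$ and $P_{23}$ be the spin two projections of the first two and the last two factors of $\beta\otimes\bar\beta\otimes\beta$. Both vanish unless the middle factor has spin one, and one of them vanishes if an outer factor has spin zero. In total spin at most two, Lemma \ref{LemRacah} bounds their sum by $1+c(1,1,1;2)=N/(N-1)$. We evaluate in the state $\tau(p\,\cdot)/\tau(p)$. By Lemma \ref{LemSchur}, we get
\[
\frac{2D_2}{d^2-1}\leq\frac N{N-1}\cdot\frac Nd.
\]
For either type, the left-hand side increases with $n$ and the right-hand side decreases. For type $v$ and $n=5$, the inequality reads $\frac{22}{15}\leq\frac43$. For type $1\oplus v$ and $n=6$, it reads $\frac{38}{35}\leq\frac{25}{24}$. Both are false.

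\emph{Step 2: The case $m=3$, type $1\oplus v$, $n=5$.}
Let $h$ be the operator on $(1\oplus v)^{\otimes2}$ which vanishes outside $v\otimes v$, and which has the values $8,3,0$ on the parts of $v\otimes v$ of spin $0,1,2$. Let $r$ be the projection onto the summand $v\otimes1$. For $i\in\Z_6$, let $h_i$ and $r_i$ be their copies on the factors $i,i+1$, and put $K:=\sum_i(h_i+\frac72r_i)$. On $W_2$, of dimension $24$, the spin zero and spin one projections of $v\otimes v$ have traces $\frac15$ and $4$. So \eqref{EqMarg} gives
\begin{equation}\label{EqK}
\langle K\rangle=\frac6{24}\left(\frac85+12+14\right)=6.9.
\end{equation}
We will bound $\langle K\rangle$ from below.

On $v\otimes v$, the operator $h$ is the compression of the sum of two maps: five times the projection onto the span of the $e_a\otimes e_a$, and the map $e_a\otimes e_b\mapsto\delta_{ab}\sum_ce_c\otimes e_c$. Let $\pi$ have no singletons. If $\{i,i+1\}$ is a block, then $h_i[\pi]=8[\pi]$. Otherwise, expanding $(1-E)\otimes(1-E)$ yields
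\begin{equation}\label{Eqh}
h_i[\pi]=5[\pi_1]-[\pi_2]-[\pi_3]+[\pi_4].
\end{equation}
Here, $\pi_1$ arises by merging the blocks of $i$ and $i+1$, $\pi_2$ by moving $i$ to the block of $i+1$, and $\pi_3$ by moving $i+1$ to the block of $i$. The partition $\pi_4$ arises from $\pi_1$ by splitting off the block $\{i,i+1\}$.

On $v^{\otimes3}$, the operator $h_1+h_2$ is at least $6,4,2$ in total spin $0,1,2$. For spin zero this is clear, and for spin two it follows from $c(1,1,1;2)=\frac13$. For spin one, we apply \eqref{Eqh} to partitions of four points. The vector $[12|34]-[14|23]$ has eigenvalue $7$. On the span of $[12|34]+[14|23]$ and $[1234]$ we get the matrix $\left(\begin{smallmatrix}9&1\\10&6\end{smallmatrix}\right)$, with eigenvalues $4$ and $11$. We infer that
\begin{equation}\label{EqOpen}
h_1+\ldots+h_{k-1}\geq4\quad\text{on the fixed vectors of }v^{\otimes k},\text{ for }2\leq k\leq5.
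\end{equation}
For $k=5$, this uses $h_1+h_2\geq2$ and $h_3+h_4\geq2$.

Next, we claim that
\begin{equation}\label{EqClosed}
H:=\textstyle\sum_{i\in\Z_6}h_i\geq7\quad\text{on the fixed vectors of }v^{\otimes6}.
\end{equation}
A basis is given by $\mathsf o:=[012345]$ and by the cyclic shifts of
\[
\mathsf t_0:=[01|2345],\qquad \mathsf w_0:=[123|450],\qquad \mathsf c_0:=[01|23|45],\qquad \mathsf r_0:=[01|34|25],
\]
with indices modulo $6,3,2,3$ respectively. Let $\mathsf T,\mathsf W,\mathsf C,\mathsf R$ be the sums over these four orbits. By \eqref{Eqh},
\begin{align*}
H\mathsf o&=18\mathsf o+\mathsf T,\\
H\mathsf t_i&=17\mathsf t_i+\mathsf t_{i-1}+\mathsf t_{i+1}+10\mathsf o-\mathsf w_{i-1}-\mathsf w_{i+1}+2\mathsf c_i+\mathsf r_i,\\
H\mathsf w_i&=12\mathsf w_i+10\mathsf o+2(\mathsf t_i+\mathsf t_{i+3})-\mathsf T,\\
H\mathsf c_i&=24\mathsf c_i+5(\mathsf t_i+\mathsf t_{i+2}+\mathsf t_{i+4})+\mathsf R,\\
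H\mathsf r_i&=16\mathsf r_i+10(\mathsf t_i+\mathsf t_{i+3})+2\mathsf C.
\end{align*}
Suppose that $H$ has an eigenvalue $\nu\leq7$. Choose an eigenvector which is also an eigenvector of the shift, with eigenvalue $\zeta$. Its coefficients on the $\mathsf t_i$ determine all the others, so they are nonzero. Eliminating the others, we find:
\begin{align*}
\zeta\text{ of order }6:&&18-\nu&=0,\\
\zeta\text{ of order }3:&&16-\nu&=\frac4{12-\nu}+\frac{20}{16-\nu},\\
\zeta=-1:&&15-\nu&=\frac{30}{24-\nu},\\
\zeta=1:&&19-\nu&=\frac4{12-\nu}+\frac{60}{18-\nu}+\frac{120}{(12-\nu)(18-\nu)}+\frac{780-50\nu}{\nu^2-40\nu+372}.
\end{align*}
The first three equations clearly have no solution $\nu\leq7$. With $\sigma:=7-\nu\geq0$, the very last fraction is $(430+50\sigma)/(141+26\sigma+\sigma^2)\leq\frac{430}{141}$. So the right-hand side of the fourth equation is at most $\frac45+\frac{60}{11}+\frac{24}{11}+\frac{430}{141}<12$. This proves \eqref{EqClosed}.

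Now decompose $x$ according to the $2^6$ summands of $(1\oplus v)^{\otimes6}$. They are preserved by $K$, and each component is fixed by $S_n^+$. Except on $1^{\otimes6}$, the operator $\sum r_i$ counts the cyclic runs of trivial factors. So $K\geq7$ on every component other than $1^{\otimes6}$: we use \eqref{EqClosed} if there is no run, \eqref{EqOpen} if there is one, and $h\geq0$ if there are more. Let $\epsilon$ be the squared norm of the component in $1^{\otimes6}$. By \eqref{EqMarg}, $\epsilon\leq\frac15$. There are six summands whose only nontrivial factors are two adjacent copies of $v$. Since contractions annihilate $x$, its component in each of them has squared norm $\epsilon/4$, and there $K=8+\frac72$. Hence
\[
\langle K\rangle\geq7-7\epsilon+6\cdot\frac\epsilon4\cdot\frac92=7-\frac\epsilon4\geq6.95,
\]
contradicting \eqref{EqK}.

\emph{Step 3: An inequality for $m\geq4$.}
Put $l:=m-2\geq2$. Cut the $2m$ factors into consecutive intervals $L,A,R,C$ of lengths $l,1,l,3$, and let $i,j,J$ be the spins of $L$, $R$ and $LAR$. On fixed vectors, $J$ is also the spin of $C$, so $J\leq3$. Let $\mathbf 1_A$ be the projection on which $A$ has spin one. Let $P\leq\mathbf 1_A$ be the projection on which moreover $AR$ has spin $j+1$, and $P'\leq\mathbf 1_A$ the one on which $LA$ has spin $i+1$. By Lemma \ref{LemRacah}, $P+P'\leq\mathbf 1_A(1+c)$ with $c=c(i,1,j;J)$.

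For a function $\phi\geq0$, put $Z:=2P-\mathbf 1_A(1+\phi(j))$. It acts on the interval $AR$, of length $m-1$. By \eqref{EqMarg}, $Z$ and its mirror image on $LA$ have the same expectation. Averaging the two, we obtain
\begin{equation}\label{EqQuad}
\frac{\Tr_{W_{l+1}}(Z)}{d_{l+1}}\leq\left\langle\mathbf 1_A\left(c-\frac{\phi(i)+\phi(j)}2\right)\right\rangle.
\end{equation}
Let $a_l(j)$ be the multiplicity of $V_j$ in $W_l$. Since $\beta\otimes W_l=W_{l-1}\oplus W_{l+1}$,
\begin{equation}\label{EqTrace}
\Tr_{W_{l+1}}(Z)=\sum_ja_l(j)g(j)-\Tr_{W_{l-1}}(Z),\qquad g(j):=2D_{j+1}-ND_j(1+\phi(j)).
\end{equation}
The multiplicities do not depend on $n$. We will need the following ones.
\begin{align*}
\text{type }v:&\quad a_2=(0,1,1),\quad a_3=(1,1,2,1),\\
\text{type }1\oplus v:&\quad a_2=(1,3,1),\quad a_3=(3,7,5,1),\quad a_4=(9,19,17,7,1).
\end{align*}

\emph{Step 4: The case $m\geq4$, except for type $1\oplus v$ with $n=5$ and $m=4$.}
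Choose $\phi(0):=2$ and $\phi(j):=[4][3]/([2j+2][2j+1])$ for $j\geq1$. If $i,j\geq1$ and $c\neq0$, then with $k=i+j+1-J$,
\[
c^2=\frac{[2i+2-k][2j+2-k]\,[2i+1-k][2j+1-k]}{[2i+2][2i+1]\,[2j+2][2j+1]}\leq\phi(i)\phi(j),
\]
because $[a][b]\leq[\frac{a+b}2]^2$ bounds the numerator by $[J+1]^2[J]^2$. If $i=0$ or $j=0$, we use $c\leq1$. So the right-hand side of \eqref{EqQuad} is at most zero, and it suffices to show that \eqref{EqTrace} is positive.

We have $2D_{j+1}-ND_j\geq\kappa D_j$ with $\kappa:=2q^{-2}-N=\sqrt{n(n-4)}-1$. Put $\eta(0):=\frac12$ and $\eta(j):=2^{1-j}$ for $j\geq1$. Then $ND_j\phi(j)\leq N^2\eta(j)$, since $[2j+4]\geq2[2j+2]$. Let $b_l:=\sum_ja_l(j)\eta(j)$. We have $Z\leq1$ and $d_l/d_{l-1}>\rho:=\frac12(d+\sqrt{d^2-4})$. Thus \eqref{EqTrace} is positive as soon as
\begin{equation}\label{EqSuff}
N^2b_l/d_l+1/\rho<\kappa.
\end{equation}
By the fusion rules, $b_{l+1}\leq\frac72b_l$ for type $v$, and $b_{l+1}\leq\frac92b_l$ for type $1\oplus v$. In both cases the factor is less than $\rho$, so $b_l/d_l$ decreases with $l$. Inserting the above multiplicities gives \eqref{EqSuff} in the following ranges.

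\begin{center}
\begin{tabular}{|l|l|l|l|l|l|}
\hline
type & $n$ & $l$ & $N^2b_l/d_l\leq$ & $1/\rho<$ & $\kappa>$\\
\hline
$v$ & $5$ & $\geq3$ & $44/56$ & $0.27$ & $1.23$\\
$v$ & $\geq6$ & $\geq2$ & $25/16$ & $0.21$ & $2.46$\\
$1\oplus v$ & $5$ & $\geq4$ & $542/551$ & $0.21$ & $1.23$\\
$1\oplus v$ & $6$ & $\geq3$ & $1125/816$ & $0.21$ & $2.46$\\
$1\oplus v$ & $7$ & $\geq2$ & $3$ & $0.21$ & $3.58$\\
$1\oplus v$ & $\geq8$ & $\geq2$ & $4$ & $0.21$ & $4.65$\\
\hline
\end{tabular}
\end{center}

Three cases are left, in which we use \eqref{EqTrace} directly. We have $g=(-4,-10,8,\frac{236}7,\ldots)$ for $n=5$, and $g=(-5,-12,\frac{121}3,\ldots)$ for $n=6$.

Let $l=2$. Where $AR$ has spin at most one, $P$ vanishes unless $j=0$, so $Z\leq-\mathbf 1_A$ there. By Lemma \ref{LemSchur}, $\Tr_{W_1}(Z)\leq-N$. Thus \eqref{EqTrace} is at least $-2+4$ for type $v$ with $n=5$, and at least $-\frac23+5$ for type $1\oplus v$ with $n=6$.

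Finally, let $l=3$ and $n=5$, with type $1\oplus v$. Where $AR$ has spin at most two, $Z\leq\mathbf 1_{j=1}-\mathbf 1_A$. By Lemma \ref{LemSchur}, $\Tr_{W_2}(Z)\leq24(\frac{28}{115}-\frac45)<-13$. Thus \eqref{EqTrace} is at least $-\frac{58}7+13>0$.

\emph{Step 5: The case $m=4$, type $1\oplus v$, $n=5$.}
Here $l=2$, $d_3=115$ and $(D_0,\ldots,D_3)=(1,4,11,29)$. We now choose $\phi:=(\frac53,\frac13,\frac1{22})$, so that $g=(-\frac83,\frac23,12)$. Where $AR$ has spin at most one, $Z\leq-\frac23\mathbf 1_A$. So \eqref{EqTrace} is at least $\frac{34}3+\frac83=14$.

If $i=0$, then $c=1$ for $J=j+1$ and $c=0$ otherwise. Up to symmetry, the other values of $c$ are as follows.

\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
$(i,j)$ & $(1,1)$ & $(1,2)$ & $(2,2)$\\
\hline
$J=3$ & $1$ & $8^{-1/2}$ & $3/22$\\
$J\leq2$ & $\leq1/3$ & $\leq88^{-1/2}$ & $\leq1/22$\\
\hline
\end{tabular}
\end{center}

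\noindent Hence the operator on the right-hand side of \eqref{EqQuad} is at most $\frac16\mathbf 1_{J=3}+\frac12\Omega$, where $\Omega:=\mathbf 1_{i=j=1,\,J=3}$. Applying \eqref{EqMarg} to $C$, we get $\langle\mathbf 1_{J=3}\rangle=\frac{29}{115}$. So \eqref{EqQuad} implies
\begin{equation}\label{EqOmega}
115\langle\Omega\rangle\geq2\left(14-\tfrac{29}6\right)>18.
\end{equation}

On the vectors fixed by $S_n^+$, the range of $\Omega$ is $\C^3\otimes\C^3\otimes\C\omega$. The first two factors are the multiplicity spaces of $v$ in $L$ and $R$, and $\omega\in v^{\otimes6}$ is the unit vector obtained by rotating the spin three projection of $v^{\otimes3}$. Let $p_k$ be the weight of $\omega$ on the subspace where the two middle factors have spin $k$. Taking a partial trace gives $p_0=D_3/(D_2D_1)=\frac{29}{44}$. Lemma \ref{LemRacah} gives $p_2=c(2,1,1;2)^2=\frac1{88}$. Therefore $p_1=\frac{29}{88}$.

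Let $C_1$ be the first factor of $C$, and let $\Omega_k$ be the projection on which $R$ and $C_1$ have spin one and $RC_1$ has spin $k$. On fixed vectors, $\Omega\leq\Omega_0+\Omega_1+\Omega_2$ and $\Omega\Omega_k\Omega=p_k\Omega$. By \eqref{EqMarg}, $\langle\Omega_k\rangle\leq3D_k/115$. From $\|\Omega x\|\leq\sum_k\sqrt{p_k}\,\|\Omega_kx\|$ we obtain
\[
115\langle\Omega\rangle\leq3\left(\sqrt{29/44}+\sqrt{29/22}+\sqrt{1/8}\right)^2<17.
\]
This contradicts \eqref{EqOmega}, and all cases are covered.
\end{proof}

\subsection{Halves of a magic unitary}

\begin{prop}\label{PropHalf}
Let $Q=\C^n$ or $Q=\C^n\oplus\C$ carry a transitive magic unitary representation of $G$, with $S_n^+$ acting in the usual way on $\C^n$. Let $\xi$ be $Q$, viewed as a $\C$-$Q$-bimodule. Then $\xi$ is Temperley-Lieb.
\end{prop}
\begin{proof}
If $Q=\C^n$, then $W_j$ restricts to $V_{j/2}$ and there is nothing to prove. So let $Q=\C^n\oplus\C$. Then $\xi$ is irreducible, $d(\xi)^2=n+1$, and $\xi$ restricts to $V_{1/2}\oplus V_0$. The spin $j/2$ occurs exactly once in $W_j$.

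Suppose that $m\geq2$ is minimal with $W_m$ reducible. By Section \ref{SectTL}, we may take the version ending with $\bar\xi$. Then $W_{m-1}\otimes\bar\xi=W_{m-2}\oplus W_m$ has at least three irreducible summands. By Frobenius reciprocity, each has dimension at least $d(W_{m-1})/d(\xi)$. Let $p$ be the projection onto those which do not contain the spin $m/2$. Then $\tau(p)\geq2/(n+1)$.

Let $P$ be the projection onto the spin $(m-1)/2$ in $W_{m-1}$. The range of $P\otimes1$ is $V_{(m-1)/2}\otimes V_{1/2}$, and $p$ annihilates its summand $V_{m/2}$. By Lemma \ref{LemSchur},
\[
\tau(p)=\frac{\tau(p(P\otimes1))}{\tau(P\otimes1)}\leq\frac{[m-1]}{\delta[m]}<\frac q\delta=\frac{1+q^2}n<\frac3{2n}<\frac2{n+1},
\]
which is a contradiction.
\end{proof}

\section{Reduced words}\label{SectWords}

\subsection{Letters and cancellations}

We start from one of the following sets of Temperley-Lieb bimodules:
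\begin{itemize}
\item[(i)] a Temperley-Lieb representation of type $v$ or $1\oplus v$;
\item[(ii)] a bimodule $\xi$ as in Proposition \ref{PropHalf};
\item[(iii)] a set of bimodules over $\C$ and $Q=\C^n$, each of which restricts to $V_{1/2}$.
\end{itemize}
A \emph{letter} is a bimodule obtained from one of these, or from its conjugate, by tensoring on both sides with invertible bimodules. Letters are again Temperley-Lieb. By \eqref{EqAdd}, an invertible bimodule has spin zero, so it restricts to a unit bimodule over $S_n^+$. Thus all letters have the same dimension $d>2$, the same spins and the same value of $\Psi$. The spins lie in $\{0,1\}$ or in $\{0,\frac12\}$.

We say that two letters $\alpha,\beta$ \emph{cancel} if $\alpha\otimes\beta$ is reducible. By Lemma \ref{LemTorsion}(b) and a comparison of dimensions, this means $\alpha\cong g\otimes\bar\beta$ with $g$ invertible. Then $\alpha\otimes\beta\cong g\oplus(g\otimes W_2)$. We call the inclusion $g\to\alpha\otimes\beta$ a \emph{cup}.

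A \emph{word} is a tensor product of letters. Its \emph{reduced part} is the orthogonal complement of the ranges of the cups between all cancelling neighbors. If all neighbors in a word cancel, we may move the invertible bimodules to one end. The word then becomes an alternating product times an invertible bimodule. In general, the reduced part of a word is the tensor product of the reduced parts of its maximal runs of cancelling neighbors. Each of these has the form $W_j(\alpha)\otimes g$, where $\alpha$ is the first letter of the run. Note that the reduced part contains the component of maximal spin of the word.

\subsection{Irreducibility of reduced words}

\begin{prop}\label{PropWords}
The reduced part of every word is irreducible.
\end{prop}
\begin{proof}
We use induction on the length $m$ of the word $\alpha_1\otimes\cdots\otimes\alpha_m$. The cases $m\leq2$ are clear.

\emph{Case 1: The last two letters cancel.} Let the last run have length $j\geq2$ and first letter $\alpha$. Let $Y$ be the reduced part of the word preceding it, or the unit if there is none. By induction, $Y$ and $Y\otimes\alpha$ are irreducible. By Lemma \ref{LemTorsion}(a), so is $Y\otimes W_j(\alpha)$.

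\emph{Case 2: The last two letters do not cancel.} Put $\alpha:=\alpha_1$ and $\beta:=\alpha_m$. Let $B$ be the reduced part of $\alpha_2\otimes\cdots\otimes\alpha_{m-1}$, and let $Y\subset\alpha\otimes B$ be that of $\alpha_1\otimes\cdots\otimes\alpha_{m-1}$. By induction, $B$, $Y$ and $B\otimes\beta$ are irreducible. Suppose that $Y\otimes\beta$ is not. Write $Y\cong Y_0\otimes W_j$ as in Lemma \ref{LemTorsion}(b), and let $Y':=Y_0\otimes W_{j-1}\subset Y\otimes\beta$.

The recursion for the $W_j$ and \eqref{EqAdd} give $\Psi(W_j)=\Psi(\beta)\,d\,U_j'(d)/U_j(d)$. By \eqref{EqConvex}, this is convex in $j$. Hence
\[
\Psi(Y)-\Psi(Y')=\Psi(W_j)-\Psi(W_{j-1})\geq\Psi(\beta)=\Psi(\alpha).
\]
We evaluate the operator $\Delta$ of Lemma \ref{LemSquare} in the normalized trace of $Y'\subset\alpha\otimes B\otimes\beta$. By Lemma \ref{LemSchur} and \eqref{EqAdd},
\begin{align*}
\tau_{Y'}(\Delta)&=\Psi(\alpha)+\Psi(B)+\Psi(\beta)+\Psi(Y')-\Psi(Y)-\Psi(B\otimes\beta)\\
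&=\Psi(\alpha)+\Psi(Y')-\Psi(Y)\leq0.
\end{align*}
On the other hand, let $P$ be the projection on which both $B$ and $\beta$ have nonzero spin. By Lemma \ref{LemSquare}, $\Delta\geq\epsilon P$ for some $\epsilon>0$. By Lemma \ref{LemSchur}, $\tau_{Y'}(P)=\tau_{B\otimes\beta}(P)$. This is positive, because the reduced part $B\otimes\beta$ contains the component of maximal spin. We have reached a contradiction.
\end{proof}

Given a word, we may replace two cancelling neighbors by the invertible source of their cup, absorb it into an adjacent letter, and repeat. If this process ends with an invertible bimodule $g$, we call the resulting morphism from $g$ to the word an \emph{iterated cup}.

\begin{cor}\label{CorCups}
The morphisms from an invertible bimodule to a word are spanned by iterated cups.
\end{cor}
\begin{proof}
The reduced part of a nonempty word is irreducible and not invertible. So the range of such a morphism lies in the sum of the ranges of the cups. By semisimplicity, the morphism is a sum of morphisms, each of which factors through one cup. We conclude by induction on the length.
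\end{proof}

\section{The proofs of Theorem \ref{ThmIrr} and Theorem \ref{ThmRed}}\label{SectProofs}

One case of both theorems is covered by the following lemma.

\begin{lem}\label{LemProduct}
Let $b$ be a representation of $G$ such that $1\oplus b$ is a magic unitary on $\C^M$. Suppose that either $M=n$ and $b$ restricts to $v$, or $M=n+1$ and $b$ is irreducible and restricts to $1\oplus v$. Let $\Gamma\subset\Pol(G)$ be a group of one-dimensional representations, and let $\Lambda$ consist of those which commute with the entries of $b$.
\begin{itemize}
\item[(a)] If $g\in\Gamma$ and $g\otimes b\cong b\otimes g$, then $g\in\Lambda$.
\item[(b)] The natural map $\mathcal A_M(\Gamma,\Lambda)\to\Pol(G)$ is injective.
\end{itemize}
\end{lem}
\begin{proof}
(a) We have $gbg^{-1}=FbF^*$ for a unitary $F$, which is an intertwiner for $S_n^+$. If $M=n$, then $F$ is scalar. If $M=n+1$, we may assume $F=F_\lambda$. The fixed vectors of $b^{\otimes3}$ and of $(gbg^{-1})^{\otimes3}$ are the same. By Proposition \ref{PropHalf}, they are those of $v'^{\otimes3}$, i.e.\ the multiples of the cubic form $\sum_{i=1}^{n+1}x_i^3$ on the hyperplane $\sum x_i=0$. So this tensor is an eigenvector of $F_\lambda^{\otimes3}$. It has nonzero components both in $v\otimes v\otimes v$ and in $1\otimes v\otimes v$. Thus $\lambda=1$.

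(b) Let $\xi$ be as in Proposition \ref{PropHalf}, so that $\xi\otimes\bar\xi=1\oplus b$. The irreducible representations of $S_M^+$ are mapped to $b_j:=W_{2j}(\xi)$. The algebra $\mathcal A_M(\Gamma,\Lambda)$ is spanned by $\Gamma$ and by the coefficients of the representations which are mapped to
\begin{equation}\label{EqNormal}
g_0\otimes b_{j_1}\otimes g_1\otimes\cdots\otimes b_{j_r}\otimes g_r,\qquad r\geq1,\quad j_i\geq1,\quad g_i\in\Gamma,\quad g_1,\ldots,g_{r-1}\notin\Lambda.
\end{equation}
For $g\notin\Lambda$, Frobenius reciprocity and (a) give
\[
\dim\End(\bar\xi\otimes g\otimes\xi)=\dim\Mor((1\oplus b)\otimes g,\,g\otimes(1\oplus b))=1.
\]
So $\bar\xi$ and $g\otimes\xi$ do not cancel, and \eqref{EqNormal} is the reduced part of a word. By Proposition \ref{PropWords}, it has no nonzero fixed vector over $G$, and hence none over $\mathcal A_M(\Gamma,\Lambda)$. Our map therefore preserves the Haar states. As these are faithful, it is injective.
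\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmIrr}]
By the main theorem of \cite{TW1}, based on \cite{TW2}, the quantum groups labelled as easy in our list are exactly the easy quantum groups $S_n^+\subset G\subset U_n^+$ with irreducible $u$. They are the cases $\mathcal O$ and $\mathcal H$ of those articles. By Section \ref{SectProd}, the $S_{n+1}^+(k,d)$ also lie between $S_n^+$ and $U_n^+$, and $tv'$ is irreducible. For them, $u\otimes\bar u$ has an irreducible summand of dimension $n$. For the easy ones, the dimensions are $1,n^2-1$ or $1,n-1,n^2-n$. So no conjugate of $S_{n+1}^+(k,d)$ is easy.

Now let $u$ be irreducible. By Propositions \ref{PropSecond} and \ref{PropTL}, we may pass to a conjugate and assume one of the following three cases. In the first two, we show that the fixed vectors in all tensor products of $u$ and $\bar u$ are spanned by vectors $T_p$, which means that $G$ is easy.

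\emph{Case 1: $u$ is Temperley-Lieb.} If $u\otimes u$ is irreducible, the only cancellations in words in $u$ and $\bar u$ are those of $u\otimes\bar u$ and $\bar u\otimes u$. Their cups are the usual pairings, and Corollary \ref{CorCups} gives $G=U_n^+$.

Otherwise, there is a cup $z\to u\otimes u$. Viewed as a matrix, it intertwines the irreducible representations $z\bar u$ and $u$, so it is a multiple of a unitary. It is also an intertwiner for $S_n^+$, so it is a multiple of some $F_\lambda$. After conjugation by a square root of $\bar\lambda$, we have $u_{ij}=zu_{ij}^*$. Taking adjoints, we see that $z$ is central. Hence, in any product of two factors $u$ or $\bar u$ with powers of $z$, the cup is the usual pairing and its source is a power of $z$. So all iterated cups are pairings, and $G$ is easy by Corollary \ref{CorCups}.

\emph{Case 2: The diagonal matrices form a subrepresentation $Q$ of $u\otimes\bar u$.} Then $Q=\C^n$ is an invariant $*$-subalgebra, so $G$ acts on it by a magic unitary. It is transitive, since $u$ is irreducible. Let $\xi$ be $Q$ as a $\C$-$Q$-bimodule, and let $\xi'$ be $u$ as a $Q$-$\C$-bimodule. Then $u=\xi\otimes\xi'$. Over $S_n^+$, this is the usual factorization $1\oplus v=V_{1/2}\otimes V_{1/2}$. We apply Corollary \ref{CorCups} to the letters obtained from $\xi$ and $\xi'$. Over $S_n^+$, every cup is a multiple of the Temperley-Lieb cup, since $V_0$ occurs only once in $V_{1/2}\otimes V_{1/2}$. So every iterated cup is a multiple of a Temperley-Lieb diagram, i.e.\ of some $T_p$. Again, $G$ is easy.

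\emph{Case 3: $u=tb$ with $M=n+1$.} As in Section \ref{SectProd}, $t$ is a one-dimensional representation. It restricts to $1$ on $S_n^+$, so Lemma \ref{LemProduct} applies to $b$ and $\Gamma=\langle t\rangle$. The map in that lemma is also surjective. Thus $G=S_{n+1}^+(k,d)$, where $\Gamma=\Z_k$ and $\Lambda=\langle t^d\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmRed}]
If $u$ is reducible, then $u=s\oplus y$ on $\C e\oplus e^\perp$, where $y$ has type $v$. We saw in Sections \ref{SectProd} and \ref{SectTrees} that the listed quantum groups are of this form and determine their marked pairs. The representation $W_2(y)$ is reducible in the first family and irreducible in the second, so the families are disjoint. It remains to show that every $G$ occurs.

\emph{Case 1: $W_2(y)$ is reducible.} By Proposition \ref{PropSecond}(a), $y=tb$. Applying Lemma \ref{LemProduct} to $\Gamma=\langle s,t\rangle$, we get $G=S_n^+(\Gamma,\Lambda)$.

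\emph{Case 2: $W_2(y)$ is irreducible.} Then $y$ is Temperley-Lieb by Proposition \ref{PropTL}. As $V_0$ occurs only once in $v\otimes v$, every cup is a multiple of the pairing on $e^\perp$. For a word $w$ in $s^{\pm1},t^{\pm1}$, define $u^w$ as in Section \ref{SectTrees}. By Corollary \ref{CorCups}, the morphisms from any one-dimensional representation to $u^w$ are spanned by noncrossing pairings $T_p$. We will repeatedly use that a composition of such pairings is a nonzero multiple of a pairing.

\emph{Step 1: The marked pair.} The set of words $w$ for which $u^w$ has a nonzero fixed vector is closed under concatenation, rotation and inversion. It is also closed under inserting or deleting two adjacent inverse letters. So it is the set of words representing the identity in a group $\Gamma$ generated by $s$ and $t$. Two words are equal in $\Gamma$ if and only if their representations are intertwined by a pairing. Hence the property that $u^w$ has a one-dimensional subrepresentation depends only on the class of $w$ in $\Gamma$. These classes form a subgroup $\Lambda$, with $s\in\Lambda$ and $t\notin\Lambda$.

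\emph{Step 2: The pair is arboreal.} The graph on $\Gamma/\Lambda$ is connected, because $s$ and $t$ generate $\Gamma$. A cycle in it would yield a relation
\[
g_0t^{\epsilon_1}g_1\cdots t^{\epsilon_r}g_r=1,\qquad r\geq3,\quad \epsilon_i=\pm1,\quad g_i\in\Lambda,\quad t^{\epsilon_i}g_it^{\epsilon_{i+1}}\notin\Lambda\ \ (0<i<r).
\]
Represent $g_i$ by a word, and choose a one-dimensional subrepresentation $\chi_i$ of it. Let $y_i$ be $y$ or $\bar y$ according to $\epsilon_i$. Composing pairings, we get a nonzero fixed vector of $\chi_0\otimes y_1\otimes\chi_1\otimes\cdots\otimes y_r\otimes\chi_r$. By Corollary \ref{CorCups}, some $y_i\otimes\chi_i\otimes y_{i+1}$ has a one-dimensional subrepresentation. This means $t^{\epsilon_i}g_it^{\epsilon_{i+1}}\in\Lambda$, a contradiction.

\emph{Step 3: The fixed vectors.} Let $w=1$ in $\Gamma$. In an iterated cup, every subword beginning and ending with two paired letters has a one-dimensional subrepresentation, so it lies in $\Lambda$. Thus the fixed vectors of $u^w$ lie in the span of the admissible pairings.

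Conversely, let $p$ be admissible. We claim that the restriction of $p$ to each such subword spans a one-dimensional subrepresentation. By induction, the interior of the subword contributes a one-dimensional representation $\chi$. The subword lies in $\Lambda$, so composing pairings shows that $y'\otimes\chi\otimes y''$ has a one-dimensional subrepresentation, where $y',y''$ are the two paired letters. It is necessarily spanned by the pairing, which proves the claim. So $T_p$ spans a one-dimensional subrepresentation of $u^w$. This subrepresentation is trivial, because $u^w$ has a fixed vector $T_{p'}$ and $\langle T_p,T_{p'}\rangle\neq0$. We conclude that $G=B_n^+(\Gamma,\Lambda)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorOrth}]
Let $G=G_0^\lambda\subset O_n^+$, with $G_0$ in the list of Theorem \ref{ThmIrr}. The fundamental representation of $G_0$ is then equivalent to its conjugate. If $G_0$ is easy, the equivalence is given by a partition, hence by the identity. So $G_0$ is $O_n^+$ or $H_n^+$, by \cite{We}. If $G_0=S_{n+1}^+(k,d)$, the counit of $S_{n+1}^+$ gives $t^2=1$, and Lemma \ref{LemProduct}(a) then gives $t\in\Lambda$. In all these cases, $G_0\subset O_n^+$. Now $G_0^\lambda$ is orthogonal if and only if $F_\lambda^2$ commutes with the fundamental representation of $G_0$, i.e.\ if $\lambda=\pm1$. The two conjugates agree for $O_n^+$. In the other three cases they differ, since the subspaces $\mu$ in the proof of Proposition \ref{PropSecond} differ.

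In the reducible case, orthogonality means $s^2=1$ and $y=\bar y$. For $S_n^+(\Gamma,\Lambda)$, the latter reads $tv=vt^{-1}$, i.e.\ $t^2=1$ and $t\in\Lambda$. For $B_n^+(\Gamma,\Lambda)$, it says that the pairing is a fixed vector of $y\otimes y$, i.e.\ $t^2=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorMax}]
If $H_n^+\subset G\subsetneq O_n^+$, then $u$ is irreducible, and $G$ is one of the six other quantum groups in the first part of Corollary \ref{CorOrth}. For each of them, $\End(u\otimes u)$ has dimension three. So it coincides with the corresponding algebra for $H_n^+$, and so does the subspace $\mu$. This leaves only $G=H_n^+$.

Let $S_n^+\subset G\subset S_{n+1}^+$, which we view in $U_n^+$ by means of $v'$. If $G$ is not transitive on $\C^{n+1}$, it fixes the last basis vector, and $G=S_n^+$. Otherwise, Proposition \ref{PropHalf} shows that all irreducible representations of $S_{n+1}^+$ stay irreducible on $G$. Then $\Pol(S_{n+1}^+)\to\Pol(G)$ preserves the Haar states, and $G=S_{n+1}^+$.
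\end{proof}

\section{Concluding remarks}\label{SectConcluding}

\subsection{The case $n=4$}

Theorem \ref{ThmIrr} is false for $n=4$. In this case $q=1$, and the representation category of $S_4^+$ is that of $SO(3)$, with $1\oplus v$ corresponding to $\C\oplus\C^3$. The inclusion $SO(3)\subset O(4)$ thus defines a subcategory, and hence a quantum group $S_4^+\subset G\subset O_4^+$. Its fundamental representation is irreducible, and $u\otimes\bar u$ has irreducible summands of dimensions $1,6,9$. For the quantum groups listed in Theorem \ref{ThmIrr}, these dimensions would be $1,15$ or $1,3,12$ or $1,4,11$.

By the same transfer, a classification for $n=4$ would contain the classification of all quantum groups between $O_3$ and $O_3^+$. This is a problem about crossings, see \cite{Ba18}, and we do not treat it here.

\subsection{Open problems}

Our argument depends on the spins coming from $S_n^+$. It says nothing about quantum groups containing only the classical group $S_n$, and in particular nothing about the maximality of $S_n\subset S_n^+$. On the other hand, Lemma \ref{LemRacah} holds for arbitrary spins, which suggests the following question.

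\begin{quest}
Let $n\geq5$, and embed $S_n^+$ into a free unitary quantum group by means of a representation $V_j$ with $j\geq2$. Are all intermediate quantum groups again built from Temperley-Lieb bimodules and discrete groups?
\end{quest}

\begin{thebibliography}{GW3}

\bibitem[AD]{AD} Y. Arano and K. De Commer, \emph{Torsion-freeness for fusion rings and tensor $C^*$-categories}, arXiv:1511.07982.

\bibitem[Ba1]{Ba99} T. Banica, \emph{Symmetries of a generic coaction}, Math. Ann. 314 (1999).

\bibitem[Ba2]{Ba18} T. Banica, \emph{Homogeneous quantum groups and their easiness level}, arXiv:1806.06368.

\bibitem[BS]{BS} T. Banica and R. Speicher, \emph{Liberation of orthogonal Lie groups}, Adv. Math. 222 (2009).

\bibitem[Br]{Br} M. Brannan, \emph{Approximation properties for free orthogonal and free unitary quantum groups}, J. Reine Angew. Math. 672 (2012).

\bibitem[CFK]{CFK} F. Cipriani, U. Franz and A. Kula, \emph{Symmetries of L\'evy processes on compact quantum groups, their Markov semigroups and potential theory}, J. Funct. Anal. 266 (2014).

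\bibitem[Fr]{Fr} A. Freslon, \emph{On two-coloured noncrossing partition quantum groups}, arXiv:1708.01042.

\bibitem[GHJ]{GHJ} F. Goodman, P. de la Harpe and V. Jones, \emph{Coxeter graphs and towers of algebras}, Springer, 1989.

\bibitem[Gr]{Gr} D. Gromada, \emph{Gluing compact matrix quantum groups}, arXiv:2006.13656.

\bibitem[GW1]{GW1} D. Gromada and M. Weber, \emph{Intertwiner spaces of quantum group subrepresentations}, arXiv:1811.02821.

\bibitem[GW2]{GW2} D. Gromada and M. Weber, \emph{Generating linear categories of partitions}, arXiv:1904.00166.

\bibitem[GW3]{GW3} D. Gromada and M. Weber, \emph{New products and $\Z_2$-extensions of compact matrix quantum groups}, arXiv:1907.08462.

\bibitem[Jo]{Jo} V. Jones, \emph{Quadratic tangles in planar algebras}, Duke Math. J. 161 (2012).

\bibitem[KL]{KL} L. Kauffman and S. Lins, \emph{Temperley-Lieb recoupling theory and invariants of 3-manifolds}, Princeton University Press, 1994.

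\bibitem[KR]{KR} A. Kirillov and N. Reshetikhin, \emph{Representations of the algebra $U_q(sl(2))$, $q$-orthogonal polynomials and invariants of links}, in: Infinite-dimensional Lie algebras and groups, World Scientific, 1989.

\bibitem[NY]{NY} S. Neshveyev and M. Yamashita, \emph{Categorically Morita equivalent compact quantum groups}, Doc. Math. 23 (2018).

\bibitem[TW1]{TW1} P. Tarrago and M. Weber, \emph{Unitary easy quantum groups: the free case and the group case}, Int. Math. Res. Not. (2017).

\bibitem[TW2]{TW2} P. Tarrago and M. Weber, \emph{The classification of tensor categories of two-colored noncrossing partitions}, arXiv:1509.00988.

\bibitem[Vo]{Vo} C. Voigt, \emph{The Baum-Connes conjecture for free orthogonal quantum groups}, Adv. Math. 227 (2011).

\bibitem[Wa1]{Wa95} S. Wang, \emph{Free products of compact quantum groups}, Comm. Math. Phys. 167 (1995).

\bibitem[Wa2]{Wa98} S. Wang, \emph{Quantum symmetry groups of finite spaces}, Comm. Math. Phys. 195 (1998).

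\bibitem[We]{We} M. Weber, \emph{On the classification of easy quantum groups}, Adv. Math. 245 (2013).

\bibitem[Wo1]{Wo87} S. L. Woronowicz, \emph{Compact matrix pseudogroups}, Comm. Math. Phys. 111 (1987).

\bibitem[Wo2]{Wo88} S. L. Woronowicz, \emph{Tannaka-Krein duality for compact matrix pseudogroups. Twisted $SU(N)$ groups}, Invent. Math. 93 (1988).

\end{thebibliography}

\end{document}
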